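\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Universal Torsors over Cubic Surfaces with Brauer Group of Order Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

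\begin{document}

\begin{abstract}
We answer the rationality question of Colliot-Th\'el\`ene and Sansuc for smooth cubic surfaces whose Brauer group has order four: in characteristic zero, their universal torsors are rational as soon as they have a point. This class includes minimal surfaces. It follows that $R$-equivalence equals Brauer equivalence, and that it is finite over finitely generated fields. Over number fields we determine the adelic closure of the rational points, apart from one explicit case.
\end{abstract}

\maketitle

\section{Introduction}

The determinantal representations of a smooth cubic surface $X$ come in $36$ transposed pairs, one for each double-six of lines. Suppose that $X$ is defined over a field $k$ of characteristic zero and has a rational point. If the Galois group fixes a double-six but exchanges its two halves, then $X$ is the determinant of a hermitian matrix
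\begin{equation}\label{eq:herm}
N \,=\, \begin{pmatrix} \ell_1 & m_3 & m_2 \\ \bar m_3 & \ell_2 & m_1 \\ \bar m_2 & \bar m_1 & \ell_3 \end{pmatrix}.
\end{equation}
Here the $\ell_i$ are linear forms over $k$, and the $m_i$ are linear forms over a quadratic extension. These matrices fill a $4$-dimensional subspace of the $9$-dimensional space of hermitian matrices. On the orthogonal subspace, the determinant defines a singular cubic threefold $Y$.

In this paper we use $Y$ to parametrize the rational points of $X$. By descent theory \cite{CTS87}, each of these points lifts to one of the universal torsors over $X$. These are varieties of dimension nine. Colliot-Th\'el\`ene and Sansuc asked: \emph{Is a universal torsor over a geometrically rational surface $k$-rational whenever it has a $k$-point?} The answer is yes for Ch\^atelet surfaces \cite{CTSSD}. Tschinkel and Zhang \cite{TZ} recently proved the same for quartic del Pezzo surfaces. The answer is no for some conic bundles and for some del Pezzo surfaces of degrees one and two \cite{Irr}. This leaves degree three. A minimal cubic surface is birational neither to a conic bundle nor to a del Pezzo surface of higher degree \cite{Man}, so the positive results do not reach it.

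The group $H^1(k,\Pic X_{\kb})$, which equals $\Br X/\Br k$ when $X(k)\neq\emptyset$, has order $1,2,3,4$ or $9$ by \cite{SD93}. Our main result (Theorem~\ref{thm:main}) gives a positive answer for all cubic surfaces for which this order is $4$. To our knowledge, these include the first minimal smooth cubic surfaces whose universal torsors are known to be rational. For this class we also solve Manin's problem \cite{Man} of describing $R$-equivalence: it equals Brauer equivalence, and it is finite over finitely generated fields (Corollary~\ref{cor:R}). For general cubic surfaces, $R$-equivalence is delicate even over $p$-adic fields with good reduction \cite{KSH, SD81}. We do not settle the rationality question for the other four orders.

Over a number field, $X(k)$ is conjectured to be dense in the Brauer--Manin set. Salberger and Skorobogatov \cite{SS} proved this when $X$ contains a rational line. Swinnerton-Dyer \cite{SD01} showed in general that the closure of $X(k)$ is a union of products of computable local classes, without deciding which products occur. For Brauer group of order four we prove the conjecture, except for one pattern of local invariants. There we reach at least half of the predicted classes (Theorem~\ref{thm:four}).

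There are three further sections. Section~\ref{sec2} shows that $Y$ is birational to a conic bundle over $X$, and that a natural conic bundle over $Y$ becomes rational after multiplying by $\Aff^2$. Section~\ref{sec3} identifies the universal torsors with this tower, up to five free parameters. Section~\ref{sec4} treats number fields.

\section{Hermitian Determinants} \label{sec2}

We write $\sim$ for birational equivalence over $k$, and $K$ for the canonical class. Throughout this section $X(k) \neq \emptyset$. Hence $X$ is $k$-unirational \cite{Kol}.

Double-sixes correspond to pairs of roots $\pm\alpha$ in the lattice $K^\perp$ of type ${\rm E}_6$. In a suitable standard basis $e_0,e_1,\ldots,e_6$ of $\Pic X_{\kb}$ we have
$$ \alpha \,=\, 2e_0-e_1-\cdots-e_6, $$
and the two sixes are $\{e_1,\ldots,e_6\}$ and $\{e_1+\alpha,\ldots,e_6+\alpha\}$. We fix a Galois-invariant double-six whose halves are exchanged. They are defined over a quadratic extension $k'=k(\sqrt d)$. Contracting one half maps $X_{k'}$ birationally onto a Severi--Brauer surface with a point, so $X_{k'}$ is rational. We write $N^*$ for the conjugate transpose of a matrix.

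The following is standard; see \cite{BK} for the real case.

\begin{proposition} \label{prop:herm}
The surface $X$ has an equation $\det N=0$ as in \eqref{eq:herm}. The matrix $N$ has rank at least $2$ at every point of $\,\PP^3(\kb)$.
\end{proposition}

\begin{proof}
The line bundle $\mathcal L$ of class $e_0$ on $X_{k'}$ is the cokernel of a $3\times 3$ matrix $N_0$ of linear forms on $\PP^3$, by \cite[Section 6]{Bea}. The transpose of $N_0$ presents $\mathcal L^{-1}(2)$, which is the conjugate of $\mathcal L$. Minimal resolutions are unique, so $N_0^*=PN_0Q$ with $P,Q\in {\rm GL}_3(k')$. This gives $N_0=(Q^*P)N_0(QP^*)$. The endomorphisms of $\mathcal L$ are scalars, so $Q^*P=\lambda$ and $QP^*=\lambda^{-1}$ for some $\lambda\in k'$. Hence $\lambda\bar\lambda=1$, and $\lambda=\mu/\bar\mu$ by Hilbert's Theorem 90. The matrix $N=\mu N_0Q$ is hermitian. A point of rank at most $1$ would be singular on $X$.
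\end{proof}

Let $\HH$ be the $k$-vector space of hermitian $3\times3$ matrices, with the pairing $\tr(NM)$. Let $D\subset\PP(\HH)$ be the determinantal cubic and $D^\circ$ its locus of rank $2$. Thus $X=D\cap\PP(\Lambda)$, where $\dim\Lambda=4$. The key property is:
\begin{equation}\label{eq:key}
\hbox{the space $\Lambda\otimes\kb$ contains no matrix of rank one.}
\end{equation}
Over $\kb$, the space $\HH$ consists of all $3\times3$ matrices. The rational fourfold $\Pi=\Res_{k'/k}\PP^2$ becomes $\PP^2\times\PP^2$, via $v\mapsto(a,b)=(v,\bar v)$. Each point of $\Pi$ defines subspaces of dimensions $5$ and $4$:
$$ T_v=\{vw^*+wv^*\}, \qquad T_v^\perp=\{M \in \HH : Mv=0\}. $$
Over $\kb$ these are $T_{a,b}=\{aw^t+ub^t : u,w \in \kb{}^3\}$ and $\{M: Ma=0,\ b^tM=0\}$.

Fix $N\in D^\circ$. The pairs $(a,b)$ with $N\in T_{a,b}$ form the graph of an isomorphism between the projectivized column and row spaces of $N$. We obtain a smooth conic bundle $\mathcal C\to D^\circ$. Let $\delta\in\Br D^\circ$ be its class. For $N={\rm diag}(c_1,c_2,0)$, the fiber is given by $v_3=0$ and $c_2v_1\bar v_1+c_1v_2\bar v_2=0$. Therefore
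\begin{equation}\label{eq:delta}
\delta(N)\,=\,(d,-c_1c_2)\,=\,(d,-m),
\end{equation}
where $m$ is any nonzero principal $2\times2$ minor of $N$.

\begin{lemma}\label{lem:chord}
Let $F \supseteq k$ be a field. If a line not contained in $D$ meets $D$ in three distinct $F$-points $N_1,N_2,N_3$, then $\delta(N_1)+\delta(N_2)+\delta(N_3)=0$ in $\Br F$.
\end{lemma}

\begin{proof}
We may assume that $d$ is not a square in $F$. Write the pencil as $sP-Q$ with $P$ invertible. The operator $P^{-1}Q$ is self-adjoint for $P$ and has distinct eigenvalues $s_1,s_2,s_3\in F$. In an eigenbasis the pencil is ${\rm diag}(c_i(s-s_i))$. By \eqref{eq:delta}, we have $\delta(N_i)=(d,-c_jc_l(s_i-s_j)(s_i-s_l))$ for $\{i,j,l\}=\{1,2,3\}$. The product of the three second entries is a square.
\end{proof}

Let $Z$ be a geometrically integral linear section of $D$, and let $b\in\Br(k'/k)$. We write $Z_b$ for a conic bundle over $Z$ whose generic fiber has the class $\delta+b$. It is well defined up to birational equivalence. A smooth point $p\in Z(k)$ defines the birational involution $t_p$ of $Z$ which swaps the two other points on a line through $p$. Lemma~\ref{lem:chord}, applied over $k(Z)$, says that $t_p^*\delta=\delta+\delta(p)$. Hence
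\begin{equation}\label{eq:translate}
Z_{\delta(p)}\,\sim\, Z_0 \qquad\hbox{for every smooth point } p\in Z(k).
\end{equation}

We now introduce $Y=D\cap\PP(\Lambda^\perp)$ and its open subset $Y^\circ=Y\cap D^\circ$. Over $\kb$, the duality between $X$ and $Y$ is classical; see \cite{HT}. We prove what we need over $k$.

\begin{proposition}\label{prop:dual}
The variety $Y$ is a geometrically integral cubic threefold. Its singular locus is $Y\setminus Y^\circ$, and this set is finite. We have $X_0\sim Y$.
\end{proposition}

\begin{proof}
We argue over $\kb$. Suppose that $uw^t\in\Lambda^\perp$. The map $N\mapsto Nu$ sends $\Lambda$ into the plane $w^\perp$. Its kernel defines a linear subspace of $X$, so that subspace is a line and the image is all of $w^\perp$. The line determines $u$ and then $w$, up to scaling. Thus $Y\setminus Y^\circ$ is finite. The differential of $\det$ at $M$ is pairing with $\adj M$. If $M$ has rank $2$, then $\adj M$ has rank $1$ and is not in $\Lambda$, by \eqref{eq:key}. So $Y$ is a cubic threefold that is smooth along $Y^\circ$. It has isolated singularities, so it is normal and integral.

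Since $\dim\Lambda+\dim T_{a,b}=9$, we have
\begin{equation}\label{eq:dims}
\dim(\Lambda\cap T_{a,b})\,=\,\dim(\Lambda^\perp\cap T_{a,b}^\perp).
\end{equation}
Let $\Delta\subset\Pi$ be the reduced locus where this number is positive. The threefold $X_0=\mathcal C|_X$ maps onto $\Delta$. The fibers are linear subspaces of $X$, so the map is injective over the complement of the $27$ lines. Hence $X_0\sim\Delta$.

Taking kernels defines a $k$-morphism $Y^\circ\to\Delta$. At a general point of $\Delta$, the right hand side of \eqref{eq:dims} is $1$. The corresponding matrix has rank $2$, because each of the finitely many points of rank one accounts for only a surface $\PP^1\times\PP^1$ in $\Delta$. Hence $Y\sim\Delta$.
\end{proof}

The next result is the source of all our parametrizations.

\begin{theorem}\label{thm:six}
The variety $Y_0\times\Aff^2$ is $k$-rational.
\end{theorem}

\begin{proof}
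Consider the variety of isotropic vectors
$$ V\,=\,\{\,(M,v)\in Y^\circ\times\Pi \,:\, v^*Mv=0\,\}. $$
Its fibers over $Y^\circ$ are geometrically integral threefolds, so $V$ is geometrically integral. The generic fiber has an equation $c_1v_1\bar v_1+c_2v_2\bar v_2=0$. In the chart $v_2=1$, this is a conic of class $\delta$ times the affine plane with coordinate $v_3$. Thus $V\sim Y_0\times\Aff^2$.

We now project to $\Pi$. The fiber over $(a,b)$ is open in the hyperplane section $S=Y\cap\{\tr(ab^tM)=0\}$. By \eqref{eq:key}, the map $(a,b)\mapsto ab^t \bmod\Lambda$ is a finite morphism from $\PP^2\times\PP^2$ to the dual of $\PP(\Lambda^\perp)$. It is onto, so the generic fiber $S$ is a smooth cubic surface over $F=k(\Pi)$.

Again by \eqref{eq:key}, each of the conditions $Ma=0$ and $b^tM=0$ imposes three independent equations on $\Lambda^\perp$. They define two lines in $S$. These lines are conjugate over $F(\sqrt d)$, and they are disjoint because $(a,b)\notin\Delta$. A general transversal of the two lines meets $S$ in one further point. This classical construction shows that $S$ is birational to $\Res_{F(\sqrt d)/F}\PP^1$. So $S$ is rational over $F$, and $V$ is rational over $k$.
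\end{proof}

We close this section with the known link between double-sixes and Brauer classes \cite{EJ, SD93}, in the form needed here.

\begin{lemma}\label{lem:two}
Every element of order two in $\Br X/\Br k$ is the class $\delta$ attached to a Galois-invariant double-six whose halves are exchanged.
\end{lemma}

\begin{proof}
An element of order two in $H^1(k,\Pic X_{\kb})$ is the coboundary of an invariant vector in $\Pic X_{\kb}/2$. After adding $K$ if necessary, this vector lies in $K^\perp/2$. Of the $63$ nonzero vectors there, $27$ are the classes $\ell+K$, where $\ell$ is a line, and $36$ are the classes of the pairs of roots $\pm\alpha$. A vector that lifts to an invariant class has zero coboundary. So our vector is the class of a root $\alpha$ on which the Galois group acts by a nontrivial sign. The cocycle sends the generator of ${\rm Gal}(k'/k)$ to $-\alpha$.

On $X_{k'}$, the rank one matrix $\adj N$ is a column of sections of $\mathcal L$ or $\bar{\mathcal L}$ times a row of sections of the other bundle. Let $m$ be a diagonal entry and $l$ a linear form over $k$. Then $\dv(m/l^2)=B+\bar B$, where $B$ has the class $e_0+K=-\alpha$. Therefore $\delta=(d,-m/l^2)$ has the same image in $H^1(k,\Pic X_{\kb})$.
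\end{proof}

\section{Rational Torsors} \label{sec3}

We start with the surfaces to which our theorem applies. The six pairs $\{e_i,e_i+\alpha\}$ define an \'etale $k$-algebra $L$ of degree six.

\begin{example}\label{ex:min}
Suppose that $L$ is a field containing $k'$. Over $k'$ the pairs form two orbits, say $\{1,2,3\}$ and $\{4,5,6\}$, and $\Pic X_{\kb}$ is a permutation module. The lattice $\Pic X_{k'}$ has the basis
$$ K,\qquad r_1=e_0-e_1-e_2-e_3,\qquad r_2=e_0-e_4-e_5-e_6. $$
The generator of ${\rm Gal}(k'/k)$ swaps the orbits and reflects in $\alpha=r_1+r_2$. So it sends $r_i$ to $-r_i$. We conclude that $H^1(k,\Pic X_{\kb})=(\ZZ/2\ZZ)^2$ and $\Pic X=\ZZ K$. In particular, $X$ is minimal and is not stably rational. For explicit cubic surfaces over $\QQ$ with Brauer group of order two or four, see \cite{EJ}.
\end{example}

Our proof needs two lemmas.

\begin{lemma}\label{lem:BrY}
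A quaternion class $(d,f)\in\Br k(Y)$ that is unramified on $Y^\circ$ equals $b$ or $\delta+b$, for some $b\in\Br(k'/k)$.
\end{lemma}

\begin{proof}
Over $k'$, the variety $\{(M,a) \in Y \times \PP^2: Ma=0\}$ is a $\PP^1$-bundle over $\PP^2$, by \eqref{eq:key}. Removing finitely many curves from it gives $Y^\circ_{k'}$. Hence $\Pic Y^\circ_{k'}$ is free on the hyperplane class $\eta$ and the pullback $\xi$ of a line in $\PP^2$. The factorization $\adj M=ab^t$ shows that $\xi+\bar\xi=2\eta$. It also gives $\dv(m/l^2)=B_0+\bar B_0$ with $B_0$ of class $\xi-\eta$. Here $m$ is a diagonal entry of $\adj M$ and $l$ is a linear form over $k$.

The function $f$ has even order along each prime divisor that stays irreducible over $k'$. So $\dv f=B+\bar B$ for some divisor $B$ on $Y^\circ_{k'}$. The class of $B$ must be $n(\xi-\eta)$ for some $n\in\ZZ$. Write $B=nB_0+\dv g$. Then $f/(g\bar g\,(m/l^2)^n)$ is a unit on $Y^\circ$, so it is a constant. The claim follows from \eqref{eq:delta}.
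\end{proof}

Two points of $X(k)$ are \emph{Brauer equivalent} if each class in $\Br X$ takes the same value on them.

\begin{lemma}\label{lem:dense}
Every Brauer equivalence class in $X(k)$ is Zariski dense.
\end{lemma}

\begin{proof}
Brauer classes of $X$ become constant on a unirational parametrization. So some equivalence class $\Omega$ is dense. Given $p\in X(k)$, choose $q\in\Omega$ general, and set $r=t_p(q)$. For general $q'\in\Omega$ let $x=t_r(q')$. The zero-cycles $r+q'+x$ and $r+q+p$ are cut out by lines, so they are rationally equivalent. Hence $x$ is Brauer equivalent to $p$. These points $x$ are dense.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a smooth cubic surface over a field $k$ of characteristic zero such that $H^1(k,\Pic X_{\kb})$ has order four. Then every universal torsor $\TT\to X$ with $\TT(k)\neq\emptyset$ is $k$-rational.
\end{theorem}

\begin{proof}
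Let $p\in X(k)$ be the image of a $k$-point of $\TT$. The classes in $\Br X$ that vanish at $p$ form a group $\mathcal B$ of order four. By Lemma~\ref{lem:two}, we are in the setting of Section~\ref{sec2}. Since $X_{k'}$ is rational, every $c\in\mathcal B$ is split by $k'$. Thus $\mathcal B\simeq(\ZZ/2\ZZ)^2$, and each $c \in \mathcal B$ is the class of a conic $C_c$ over $F=k(X)$. For a basis $c,c'$ of $\mathcal B$, let $U$ be a $k$-variety with the function field $F(C_c\times C_{c'})$. The conics $C_{c'}$ and $C_{c+c'}$ become isomorphic over $F(C_c)$, so the birational type of $U$ does not depend on the basis.

\smallskip
\emph{Step 1: We have $\TT\sim U\times\Aff^5$.}
The torsor $\TT$ is under the torus with character lattice $\Pic X_{\kb}$. This lattice has the Galois-stable filtration
$$ \alpha^\perp\cap K^\perp\ \subset\ \alpha^\perp\ \subset\ \Pic X_{\kb}. $$
The first term is spanned by the differences $e_i-e_j$ for $1 \le i,j \le 6$. It is the character lattice of $(\Res_{L/k}\Gm)/\Gm$. The two successive quotients are $\ZZ$ with the trivial action and $\ZZ$ with the sign action of ${\rm Gal}(k'/k)$. We obtain a tower
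$$ \TT\longrightarrow\TT_1\longrightarrow\TT_2\longrightarrow X $$
of torsors under the norm one torus of $k'/k$, under $\Gm$, and under $(\Res_{L/k}\Gm)/\Gm$.

The last torus is open in $\PP(L)$ and acts on it by projective transformations. So $\TT_2$ is open in a Severi--Brauer scheme of relative dimension $5$ over $X$. Its class $c$ vanishes at $p$, so $c\in\mathcal B$. A Severi--Brauer variety of dimension $5$ with the class of a conic is birational to that conic times $\Aff^4$, by \cite{Roq}. Hence $k(\TT_1)$ is purely transcendental of degree $5$ over $F(C_c)$. The generic fiber of $\TT\to\TT_1$ is an affine conic $C$.

The variety $\TT_{\kb}$ has only constant units and has trivial Picard group \cite[\S 2.1]{CTS87}. So every class in $\mathcal B$ becomes constant on $\TT$, and the constant is zero by the choice of $p$. The kernel of $\Br F\to\Br k(\TT_1)$ is generated by $c$. The kernel of $\Br k(\TT_1)\to\Br k(\TT)$ is generated by the class of $C$. Since $|\mathcal B|=4$, we conclude that $c\neq0$ and that $C$ has the class of any $c'\in\mathcal B\setminus\{0,c\}$. Hence $C$ is the base change of $C_{c'}$. This proves Step 1.

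\smallskip
\emph{Step 2: We have $U\sim Y_0$.}
Set $a=\delta(p)$ and $c_0=\delta+a\in\mathcal B$. By \eqref{eq:translate} and Proposition~\ref{prop:dual}, we can identify the fields
$$ F(C_{c_0})\,=\,k(X_a)\,\simeq\, k(Y). $$
Suppose that a class $c' \in \mathcal B$ becomes constant in this field. Then $c'$ or $c'+c_0$ is constant on $X$, and hence zero. So $\mathcal B/\langle c_0\rangle$ injects into $\Br k(Y)/\Br k$. The classes in its image are unramified and split by $k'$. By Lemma~\ref{lem:BrY}, the image has order at most two. Therefore $c_0\neq0$, and a class $c'\in\mathcal B\setminus\{0,c_0\}$ becomes the class $\delta+b$ on $Y$, for some $b \in \Br(k'/k)$. Using the basis $c_0,c'$, we find $U\sim Y_b$.

Both conics that define $U$ split over the points of $X(k)$ that are Brauer equivalent to $p$. By Lemma~\ref{lem:dense}, the $k$-points are Zariski dense in $U$, and hence in $Y_b$. So there is a point $y\in Y^\circ(k)$ with $\delta(y)=b$. Now \eqref{eq:translate} gives $Y_b\sim Y_0$.

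\smallskip
The two steps yield $\TT\sim Y_0\times\Aff^5$. This is $k$-rational by Theorem~\ref{thm:six}.
\end{proof}

\begin{corollary}\label{cor:R}
For $X$ as in Theorem~\ref{thm:main}, the relations of $R$-equivalence, rational equivalence and Brauer equivalence on $X(k)$ coincide. If $k$ is finitely generated over $\QQ$, then $X(k)/R$ is finite.
\end{corollary}

\begin{proof}
Each of the three relations implies the next. Let $x$ be Brauer equivalent to $p$. Choose Severi--Brauer schemes over $X$ that represent a basis of $\mathcal B$, and let $W$ be their fiber product. Then $W$ is smooth, projective and stably birational to $U$. By Step 2 and Theorem~\ref{thm:six}, it is stably rational. So $W(k)/R$ is a single point \cite{CTS77}. Both $p$ and $x$ lift to $W(k)$, so they are $R$-equivalent.

Over a finitely generated field, finitely many universal torsors suffice to lift all of $X(k)$, by \cite[\S 2.7]{CTS87}. Points that lift to the same torsor are Brauer equivalent.
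\end{proof}

\begin{remark}
The tower in Step 1 exists for every invariant double-six. We used the order of $\mathcal B$ to see that the conic $C$ comes from $X$. If the Brauer group has order two, then $C$ may depend on the five extra parameters, and our argument does not apply.
\end{remark}

\section{Adelic Points} \label{sec4}

Now let $k$ be a number field with ring of ad\`eles $\mathbf A$. We say that a smooth projective rationally connected variety $W$ has property (BM) if $W(k)$ is dense in the Brauer--Manin set $W(\mathbf A)^{\Br}$. This is a stable birational invariant. We rely on two known theorems.
\begin{itemize}
\item A quartic del Pezzo surface with a $k$-point has (BM), by Salberger and Skorobogatov \cite{SS}. Hence so does a smooth cubic surface with a $k$-line.
\item Let $W\to\PP^1$ have geometrically rational generic fiber, and suppose that each closed fiber has a geometrically integral component of multiplicity one. If all but finitely many fibers over $\PP^1(k)$ have (BM), then so does $W$. This is due to Harari \cite{Har}.
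\end{itemize}
Harari combined these to treat cubic hypersurfaces that contain a line. We use his approach for $Y$, which contains a rational line even when $X$ does not. The first result needs no assumption on the Brauer group.

\begin{theorem}\label{thm:approx}
Let $X$ and $\delta$ be as in Section~\ref{sec2}, and let $a\in\{0\}\cup\delta(X(k))$. Every point $(x_v)\in X(\mathbf A)^{\Br}$ with $\delta(x_v)=a$ in $\Br k_v$ for all $v$ lies in the closure of $X(k)$.
\end{theorem}

\begin{proof}
We first find a line in $Y^\circ$. Choose $N\in X(k)$ outside the $27$ lines. The equation $NMN=0$ says that $M$ is orthogonal to the $4$-dimensional space $N\HH N$. That space meets $\Lambda$ nontrivially, as both contain $N$. So the solutions $M\in\Lambda^\perp$ contain a $k$-line $\ell$, and they all satisfy $\det M=0$. For a solution $uw^t$ of rank one, we would have $Nu=0$ or $w^tN=0$. By the proof of Proposition~\ref{prop:dual}, this would put $N$ on a line of $X$. Hence $\ell\subset Y^\circ$.

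The hyperplanes through $\ell$ form a net. Those tangent at a point of $\ell$ form at most a curve in this net. By Bertini's theorem, a general member cuts out a smooth surface.

We claim that only finitely many hyperplane sections of $Y_{\kb}$ fail to be integral. Let such a section be given by a matrix $n\notin\Lambda$. It is singular along a curve, and at its singular points in $Y^\circ$ we have $\adj M\in\Lambda+\langle n\rangle$. By \eqref{eq:key}, this space contains only finitely many matrices $ab^t$ up to scaling. So one of them is attained along a curve, and it defines the hyperplane. By \eqref{eq:dims}, the space $\Lambda\cap T_{a,b}$ is then a line of $X$. The matrices on this line do not all have the same column space $A$. Otherwise, within the $4$-dimensional space $\{aw^t+ub^t:u\in A\}$, the line would meet the hyperplane $\{aw^t\}$, against \eqref{eq:key}. Since $a$ lies in all these column spaces, the line determines $a$. It determines $b$ in the same way. This proves the claim.

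A general pencil in our net therefore has only geometrically integral members. All but finitely many are smooth cubic surfaces that contain $\ell$. By the two theorems above, smooth projective models of $Y$ have (BM).

Let $W\to X$ be a Severi--Brauer scheme of class $\delta+a$. It is stably birational to $X_a\sim Y$, so it has (BM). The point $(x_v)$ lifts to $W(\mathbf A)$. The map $\Br X\to\Br W$ is onto, so every lift lies in $W(\mathbf A)^{\Br}$. We approximate a lift and project to $X$.
\end{proof}

We return to the case where $H^1(k,\Pic X_{\kb})$ has order four. Suppose that $X(\mathbf A)\neq\emptyset$. The first paragraph in the proof of Lemma~\ref{lem:two} gives an invariant double-six. The surface $X_{k'}$ is birational to a Severi--Brauer surface with points everywhere locally, so it has a $k'$-point. Joining this point to its conjugate shows that $X(k)\neq\emptyset$. Thus the Hasse principle holds, as is well known.

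Lemma~\ref{lem:two} provides representatives $\delta_1,\delta_2,\delta_3$ for the nonzero elements of $\Br X/\Br k$. Their sum is a constant killed by $2$. It is also killed by $3$, by Lemma~\ref{lem:chord}, so it is zero. For each place $v$, the local invariants of $\delta_1,\delta_2,\delta_3$ define a locally constant map
$$ \varepsilon_v\,:\,X(k_v)\,\longrightarrow\,\Gamma=\{000,\,011,\,101,\,110\}\,\subset\,(\ZZ/2\ZZ)^3. $$
Its image $\Gamma_v$ is a subgroup, by Lemma~\ref{lem:chord}, and it is zero for almost all $v$. The Brauer--Manin set is the preimage of the finite group
$$ I\,=\,\Bigl\{\,(\gamma_v)\in\bigoplus_v\Gamma_v\ :\ \sum_v\gamma_v=0\,\Bigr\}. $$
We call $X$ \emph{exceptional} if no $\Gamma_v$ equals $\Gamma$, but all three subgroups of order two occur among the $\Gamma_v$.

\begin{theorem}\label{thm:four}
Let $X$ be a smooth cubic surface over a number field $k$, with $X(\mathbf A) \neq \emptyset$, such that $H^1(k,\Pic X_{\kb})$ has order four. The local invariants identify $X(k)/R$ with a subgroup $J\subseteq I$ of index at most two, and the closure of $X(k)$ in $X(\mathbf A)$ is the preimage of $J$. If $X$ is not exceptional, then $J=I$, so $X(k)$ is dense in $X(\mathbf A)^{\Br}$.
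\end{theorem}

\begin{proof}
Let $J \subseteq I$ be the image of $X(k)$. It is a subgroup by Lemmas~\ref{lem:chord} and~\ref{lem:dense}. A class in $\Br k$ is determined by its local invariants, so $J=X(k)/R$ by Corollary~\ref{cor:R}. By Theorem~\ref{thm:approx}, the closure of $X(k)$ is the preimage of $J$.

Consider an element of $I$ that has the same nonzero entry at two places and is zero elsewhere. One of the classes $\delta_i$ vanishes at all places on its preimage. Theorem~\ref{thm:approx}, with $a=0$, shows that this element lies in $J$. Let $I_0$ be the subgroup generated by these elements.

If $\Gamma_w=\Gamma$ for some $w$, then we can move all entries of an element of $I$ to the place $w$ modulo $I_0$. Hence $I_0=I$. Otherwise every $\Gamma_v$ has order at most two. For an element of $I$, let $n_1,n_2,n_3$ count its entries $011$, $101$ and $110$. These three numbers have the same parity, and they are even precisely on $I_0$. So $I_0$ has index two if $X$ is exceptional, and $I_0=I$ if it is not.
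\end{proof}

\begin{remark}
For an exceptional surface, one rational point with $n_1,n_2,n_3$ odd suffices to prove density in the Brauer--Manin set. We do not know how to construct such a point in general.
\end{remark}

\end{document}
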